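\documentclass[a4paper]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm,thm-restate,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathbb H}
\newcommand{\K}{\mathcal K}
\newcommand{\PP}{\mathbf P}
\newcommand{\Y}{\mathcal Y}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\TT}{\mathcal T}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lessapprox}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fn}{\mathfrak n}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Blow-up of the density at a free boundary]{Finite-time blow-up of the
density for the planar compressible Navier--Stokes equations with a free boundary}
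\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct smooth solutions of the two-dimensional barotropic Navier--Stokes
equations, with constant viscosities, a free boundary and no external force,
whose density becomes infinite in finite time. The result holds for every
adiabatic exponent $\gamma\ge1$, provided the ratio $\lambda/\mu$ of the
viscosities is large. The velocity stays bounded, the density stays away from
zero, and the boundary never touches itself. It forms a cusp of order
$\frac32-\frac{\gamma\mu}{\lambda+2\mu}$. The proof uses a cancellation like the one
in the curvature equation that Cantero and Maga\~na found for aggregation patches.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A basic question about compressible fluids is whether viscosity prevents the
density from becoming infinite. We study it for a planar barotropic fluid bounded
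by a free surface. The fluid fills a bounded domain $\Omega_t\subset\mathbb R^2$
that moves with the velocity $u$, and
\begin{equation}\label{NS}
\begin{cases}
\partial_t\rho+\dv(\rho u)=0,\qquad \rho(\partial_tu+u\cdot\nabla u)=\dv S
 &\text{in }\Omega_t,\\
S=\mu(\nabla u+\nabla u^T)+(\lambda\dv u-\rho^\gamma+p_e)\,\mathrm{Id},\\
Sn=0&\text{on }\partial\Omega_t.
\end{cases}
\end{equation}
The viscosities $\mu,\lambda>0$, the exponent $\gamma\ge1$ and the exterior
pressure $p_e\ge0$ are constants. The density is positive up to the boundary.

The local theory of \eqref{NS} goes back to Tani \cite{Ta} and to Secchi and Valli
\cite{SV}; see also \cite{EBS}. Zaj\k{a}czkowski \cite{Za} obtained global
solutions near equilibrium. For large data, most of what is known concerns fixed
domains or the whole space. Smooth solutions are global in one dimension
\cite{KS}. In a fixed planar domain they continue as long as the density is
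bounded \cite{SZ}. In the whole plane, Danchin and Mucha \cite{DM} proved global
regularity when $\lambda$ is large in terms of the data.

The classical examples of breakdown need a singular force \cite{Va} or an initial
vacuum \cite{Xi}. Blow-up from smooth positive densities was discovered by Merle,
Rapha\"el, Rodnianski and Szeftel \cite{MRRS}; see also \cite{BCG}. Their
implosions are three-dimensional, have unbounded velocity, and require
$\gamma<1+2/\sqrt3$, so that viscosity is a perturbation. To our knowledge, no
smooth unforced planar solution with constant viscosities and positive density
was known to develop an infinite density, with or without a boundary.

For incompressible viscous free surfaces, self-contact of a smooth boundary was
obtained in \cite{CCFGG,CS}, and recently with surface tension in \cite{GG}.
Cusps are known for incompressible Stokes flow without inertia. Howison and
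Richardson \cite{HR} found exact solutions, driven by a sink, that develop cusps
in finite time. These are the closest predecessors of our construction. A local
description of Stokes cusps is given in \cite{BEF}.

Our main result shows that viscosity does not keep the density bounded in
\eqref{NS}.

\begin{restatable}[Blow-up of the density]{theorem}{blowup}\label{main}
There is an absolute constant $a_0>0$ with the following property. If
\[
a:=\frac{2\gamma\mu}{\lambda+2\mu}\le a_0,
\]
then \eqref{NS} has a $C^\infty$ solution on a finite interval $[0,T)$, bounded by
regular Jordan curves, with a particle $z_0(t)\in\partial\Omega_t$ such that the
following hold.
\begin{enumerate}
\item Uniformly for $0\le t<T$ and $z\in\overline{\Omega_t}$,
\[
\rho(z,t)\simeq\bigl(|z-z_0(t)|+(T-t)^2\bigr)^{-\mu/(\lambda+2\mu)}.
\]
\item The velocity is bounded, and the curvature at $z_0(t)$ is comparable to
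$-(T-t)^{-2}$.
\item As $t\to T$, the boundary converges to a Jordan curve that is regular and
$C^2$ except at one point. In coordinates centered there, it consists of two arcs
$x_2=\pm\varphi(x_1)$, $x_1\ge0$, with $\varphi(x_1)\simeq x_1^{(3-a)/2}$.
\end{enumerate}
\end{restatable}

Extending the solution trivially in a periodic variable $x_3$ gives a
three-dimensional blow-up for every $\gamma\ge1$. The free boundary is essential.
We make no claim about the Cauchy problem in the whole plane, or about moderate
values of $\lambda/\mu$.

Our argument has a parallel in an idea of Cantero and Maga\~na \cite{CM}. Kiselev and Luo
\cite{KL} had shown that the equation for the curvature $\kappa$ of a vortex patch
contains the Hilbert transform of $\kappa$. It is observed in \cite{CM} that for
aggregation patches the corresponding singular term is tangential, so that it
acts on the arc-length metric $g$ and not on the shape. Then $g^3$ is an
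integrating factor, and $g^3\kappa$ is driven by more regular terms.

We find the same structure at a stress-free viscous boundary, and use it to
create a singularity. A second primitive $q$ of $g^3\kappa$, suitably corrected,
solves a transport equation from which the strain rate has disappeared
(Propositions~\ref{prop:q} and~\ref{prop:top}). We can therefore control the
shape while $g$ tends to zero at one particle and the strain rate grows like
$(T-t)^{-1}$. At that particle the density behaves like
$g^{-2\mu/(\lambda+2\mu)}$.

The price of an unbounded density is an unbounded pressure. It forces the
equation for $q$, and it displaces the two sides of the forming cusp by
$x_1^{(3-a)/2}$. This is more than the width $x_1^{3/2}$ of an ordinary cusp. If
the displacement had the wrong sign, the two sides would collide while the
density was still finite. The sign is that of a moment of a self-similar density
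profile, and we determine it using the theory of Stieltjes functions
(Proposition~\ref{prop:sign}).

Several other tools are borrowed. The Taylor coefficients of $q$ are the moments
that Cummings, Howison and King \cite{CHK} showed to be conserved in
incompressible Stokes flow. The complex identities are those of plane elasticity
\cite{Mu}. The effective flux and the energy estimates for material derivatives
follow Hoff \cite{Ho}. Weights that decrease along outgoing trajectories are a
standard device in the study of self-similar blow-up.

\subsection{Outline of the paper}
Section~\ref{sec:local} recalls the local theory, and Section~\ref{sec:curv}
derives the equation for $q$. Section~\ref{sec:cusp} contains estimates that are
uniform as the domain approaches a cusp. The density profile is studied in
Section~\ref{sec:profile}. We choose the data and control the solution in
Section~\ref{sec:boot}, and prove Theorem~\ref{main} in Section~\ref{sec:end}.

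\subsection{Notation, conventions and function spaces}
Rescaling space and time, we take $\mu=1$. We set
\[
\nu=\lambda+2,\qquad \theta=1-1/\nu,\qquad p=\rho^\gamma-p_e,\qquad
\Sigma(v)=\nabla v+\nabla v^T+\lambda\dv v\,\mathrm{Id}.
\]
Thus $a=2\gamma/\nu$, and $2/\nu$, $1-\theta$ and $1/(\lambda+1)$ are at most $a$.
We identify $\mathbb R^2$ with $\mathbb C$ and write $\partial,\bar\partial$ for
the complex derivatives. The unit tangent is $\tau$, and $\partial_s$ is the
arc-length derivative.

We denote the unit disk by $\D$, its boundary by $\T=\{e^{i\xi}\}$, and the right
half-plane by $\HH$. The variable in $\D$ is $\zeta$, and $w=1-\zeta$. The norm of
$H^s(\T)$ is $|\cdot|_s$, and that of $L^r(\Omega_t)$ is $\|\cdot\|_r$. For
holomorphic $F$ we have $\|F\|_{H^m(\D)}\simeq|F|_{m-1/2}$. The projection $P_+$
keeps the Fourier modes $j\ge0$, and $\Lambda^s$ multiplies the $j$th mode by
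$(j_+)^s$. For $\psi$ bounded and holomorphic, let
\[
T_\psi F=P_+(\bar\psi F),\qquad
\K G(\zeta)=\frac1\pi\int_\D\frac{G(\zeta')}{1-\zeta\bar\zeta'}\,dA(\zeta'),\qquad
\PP G=(\zeta\K G)'.
\]
Then $\PP$ is the Bergman projection. Expansion in Fourier series gives, for
holomorphic $F$ and $s\ge0$,
\begin{gather*}
T_\psi T_\phi=T_{\psi\phi},\qquad T_\psi\K G=\K[\bar\psi G],\qquad
\zeta\K[F']=F-F(0),\\
|\K G|_{s+1/2}\lesssim\|G\|_{H^s(\D)}.
\end{gather*}
Since $\bar w=-\bar\zeta w$ on $\T$,
\begin{equation}\label{weight}
|w^jF|_s\lesssim|T_{w^j}F|_s+|F|_0.
\end{equation}
Finally, for $s>0$ and $r\ge0$,
\begin{equation}\label{toep}
|T_\psi F|_s\lesssim\sup_\D\bigl[(1-|\zeta|)^r|\psi|\bigr]\,|F|_{s+r}.
\end{equation}
Indeed, the adjoint of $T_\psi$ is multiplication by $\psi$, and
$|E|_{-s}^2\simeq\int_\D|E|^2(1-|\zeta|)^{2s-1}$ for holomorphic $E$.

\section{Smooth solutions}\label{sec:local}

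Let $D_t=\partial_t+u\cdot\nabla$ and $u_j=D_t^ju$. We differentiate in time the
identity $\int\rho u_1\cdot\phi+\int S:\nabla\phi=0$, where $D_t\phi=0$. The stress
is then replaced successively by $S_0=S$ and
$S_{j+1}=D_tS_j+S_j\dv u-S_j\nabla u^T$. Hence
\begin{equation}\label{hier}
\rho u_{j+1}=\dv\bigl(\Sigma(u_j)+G_j\bigr)\ \text{ in }\Omega_t,\qquad
\bigl(\Sigma(u_j)+G_j\bigr)n=0\ \text{ on }\partial\Omega_t.
\end{equation}
With $\ZZ=(\nabla u,\rho^\gamma,1)$, and $*$ denoting products with constant
coefficients,
\[
G_0=-p\,\mathrm{Id},\qquad G_1=\ZZ*\ZZ,\qquad G_2=\ZZ*\nabla u_1+\ZZ*\ZZ*\ZZ.
\]
At $t=0$ the interior equations express each $u_j$ in terms of the data. The data
are \emph{compatible} if all the boundary conditions in \eqref{hier} hold.

\begin{prop}[Local existence and continuation]\label{prop:local}
Smooth compatible data with positive density generate a unique smooth solution of
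\eqref{NS} on a maximal interval $[0,T)$. If $T<\infty$, then one of the following
is unbounded: $\|\rho\|_{C^2}$, $\|1/\rho\|_\infty$, $\|u\|_{C^{2,1/2}}$, the
$C^{2,1/2}$ norm of $\partial\Omega_t$, or its arc-chord constant.
\end{prop}

This is the classical local theory \cite{Ta,SV,EBS}. We recall why it holds in
this form. In Lagrangian coordinates the density is the initial density divided
by $\det\nabla X$, where $X$ is the flow. The velocity $v=\partial_tX$ solves a
parabolic system with a conormal boundary condition, whose coefficients are
smooth functions of $\nabla X=\mathrm{Id}+\int_0^t\nabla v$. The Schauder estimates
of \cite{So} and a contraction give a solution in each parabolic H\"older class of
order $m+\frac12$, $m\ge2$. For $m=2$ the lifespan depends only on the listed
quantities. For larger $m$ the estimate is linear in the highest norm of
$\nabla X$, so Gronwall's lemma gives the same lifespan.

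\section{The curvature equation for a viscous boundary}\label{sec:curv}

Let $f:\D\to\Omega$ be a conformal map onto a smooth domain, and let $J=|f'|^2$.
Functions on $\Omega$ are identified with their compositions with $f$. The symbol
$\nabla$ always means the gradient in $\Omega$, and $\nabla_\zeta$ is the gradient
in $\D$. We first consider the static problem
\begin{equation}\label{static}
\dv\bigl(\Sigma(v)-P\,\mathrm{Id}\bigr)=F\ \text{ in }\Omega,\qquad
\bigl(\Sigma(v)-P\,\mathrm{Id}\bigr)n=0\ \text{ on }\partial\Omega,
\end{equation}
and define
\[
h=\nu\dv v-P+i\operatorname{curl}v,\qquad k=f'h,\qquad
\sigma=(\lambda+1)\dv v-P=\theta\re h-P/\nu.
\]

\begin{lemma}[Complex form of the equations]\label{lem:cx}
Problem \eqref{static} is equivalent to $2\bar\partial h=F$ in $\Omega$ and
$\partial_sv=\frac12h\tau$ on $\partial\Omega$. Its solutions satisfy
\begin{equation}\label{stress}
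2\PP[f'\sigma]=-\K[\bar\zeta FJ].
\end{equation}
\end{lemma}

\begin{proof}
The stress acts on vectors by $e\mapsto\sigma e+2\bar\partial v\,\bar e$, and
$2\partial v=\dv v+i\operatorname{curl}v=h-\sigma$. So its divergence is
$2\bar\partial\sigma+4\partial\bar\partial v=2\bar\partial h$. The boundary
condition reads $2\bar\partial v=\sigma\tau^2$, which is the same as
$\partial_sv=\partial v\,\tau+\bar\partial v\,\bar\tau=\frac12h\tau$.

Testing \eqref{static} with $\psi$ and $i\psi$, for $\psi$ holomorphic, gives
$\int_\Omega F\bar\psi=-2\int_\Omega\sigma\overline{\psi'}$. The choice
$\psi=(f^{-1})^{j+1}$ gives the $j$th Taylor coefficient of \eqref{stress}.
\end{proof}

Now let $(\Omega_t,\rho,u)$ be a smooth solution, symmetric about the real axis.
We take $f(\cdot,t)$ with real Taylor coefficients, $f'(0,t)>0$, and $f(0,t)$
independent of $t$. We use Lemma~\ref{lem:cx} with $(v,P,F)=(u,p,\rho u_1)$. Since
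the boundary moves with the fluid, there is a real odd function $b(\xi,t)$ such
that
\begin{equation}\label{kin}
f_t+bf_\xi=u\quad\text{on }\T.
\end{equation}
We write $b=b_++\bar b_+$, where $b_+$ has only positive modes. Set
\[
\TT F=P_+(\bar f_\xi F)=-iT_{\zeta f'}F,\qquad q=\K J=i\TT f,\qquad
\fa=\rho u_1J.
\]
The operator $\TT$ is inverted by $F-F(0)=i\zeta T_{1/f'}\TT F$. In particular,
\begin{equation}\label{invert}
f=f(0)+\zeta T_{1/f'}q.
\end{equation}

\begin{prop}[Equation for $q$]\label{prop:q}
We have $\TT b_+=P_+\bar u$, $\Lambda\TT b_+=-\frac14\K\bar\fa$, and
\begin{equation}\label{qeq}
q_t=\Lambda\TT(b_+f)-i\Lambda(\bar b_+q)+\frac{\K[pJ]}{\lambda+1}
+\frac{\lambda+3}{2\lambda+2}\K[\sigma J]+\frac14\K[f\bar\fa].
\end{equation}
\end{prop}

\begin{proof}
For a function $G$ on $\overline\Omega$, Green's formula gives
$iP_+(G\bar f_\xi)=\K[(\partial G)J]$. By Lemma~\ref{lem:cx},
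$\bar u_\xi=\frac12\bar h\bar f_\xi$ on $\T$, and
$\partial\bar h=\frac12\rho\bar u_1$. Hence $iP_+\bar u_\xi=\frac14\K\bar\fa$.
Conjugating \eqref{kin} and applying $P_+$ now gives the first two identities.

By \eqref{kin} again,
\[
\partial_t(f\bar f_\xi)+\partial_\xi(bf\bar f_\xi)
=u\bar f_\xi+f\bar u_\xi=\bigl(u+\tfrac12z\bar h\bigr)\bar f_\xi .
\]
We apply $iP_+$ and use
\[
\partial\bigl(u+\tfrac12z\bar h\bigr)=\dv u+\tfrac12\sigma+\tfrac14z\rho\bar u_1,
\qquad \dv u=\frac{\sigma+p}{\lambda+1}.\qedhere
\]
\end{proof}

\begin{remark}
Let $g=|f_\xi|$. To leading order,
$\re\Lambda^2q=\im(\bar f_\xi f_{\xi\xi})=g^3\kappa$, so \eqref{qeq} is an
integrated curvature equation with the integrating factor of \cite{CM}. The
strain rate appears in it only through $\K[\sigma J]$, and by \eqref{stress} this
term is determined by the acceleration. In particular, no term multiplies the
strain rate by the Hilbert transform of the curvature.
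\end{remark}

\section{Estimates for domains close to a cusp}\label{sec:cusp}

The function $f_*=-w^2/2$ maps $\D$ onto a cardioid. Let $\delta>0$ be a small
absolute constant. A conformal map $f$ as above is \emph{admissible} if
\begin{equation}\label{adm}
0<\e:=f'(1)\le\e_0,\qquad |f-f_*|_3\le\delta,\qquad |q|_{9/2}\le\e^{-2a}.
\end{equation}
We put
\[
c_f=-f''(1),\qquad \ell=\e/c_f,\qquad Z=w+\ell,\qquad d=|Z|.
\]
Since $H^3(\T)\subset C^{2,1/2}$, we have $c_f=1+O(\delta)$ and
\begin{equation}\label{taylor}
f'=c_fZ+O(\delta|w|^{3/2}),\qquad |f'|\simeq d\simeq\e+|w|,\qquad d\ge1-|\zeta|.
\end{equation}

From now on, implicit constants may depend on $\lambda,\gamma,p_e$, but not on
$\e_0$, $\e$ or $t$. We write
\[
A\la B\quad\text{if}\quad A\lesssim\e^{-C_0a}B\ \text{ with $C_0$ an absolute constant.}
\]
This absorbs powers of $\log(1/\e)$. Only finitely many exponents $C_0$ occur. We
choose $a_0$ so that all of them satisfy $C_0a_0<10^{-3}$. The number $\e_0$ is
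chosen last, as small as needed.

Define
\[
\|v\|_{m,r}^2=\sum_{j\le m}\int_\D d^{2(j-r-1)}|\nabla_\zeta^jv|^2,\qquad
\|v\|_\Y=\|v\|_{H^2(\D)}+\sum_{j=1,2}\|d^j\nabla_\zeta^{2+j}v\|_{L^2(\D)}.
\]
We write $v=\OO_m(Nd^r)$ if $\|v\|_{m,r}\la N$. Sobolev's inequality on the
rescaled sets $\D\cap B(\zeta,d(\zeta)/10)$, and H\"older's inequality, give
\begin{gather*}
\|v\tilde v\|_{m,r+\tilde r}\lesssim\|v\|_{m,r}\|\tilde v\|_{\max(m,2),\tilde r},
\qquad |v|\lesssim d^r\|v\|_{2,r},\\
\|v\|_{m,r}\lesssim\|v\|_{m,r'}\lesssim\e^{r-r'}\|v\|_{m,r}\quad(r\le r'),\qquad
\|v\|_s\lesssim\|v\|_{1,-4/s}\quad(2\le s<\infty),\\
\|v\|_{0,-2}\simeq\|v\|_2,\qquad\|v\|_{0,-1}\la\|v\|_4,\qquad
\|v\|_{1,0}\la\|v\|_{H^1(\Omega)}.
\end{gather*}
We use these rules without comment. The space $\Y$ is an algebra. Since
$H^2(\D)\subset W^{1,2/a}(\D)\subset C^{1-a}$,
\begin{equation}\label{Yemb}
\|v-v(1)\|_{4,1}\la\|v\|_\Y.
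\end{equation}

\begin{lemma}[Bounds for the conformal map]\label{lem:f}
If $f$ is admissible, then $|f|_{7/2+r}\la\e^{-r}$ for $0\le r\le1$,
$\|f'\|_\Y\la1$, and $f'=c_fZ+\OO_4(d^2)$.
\end{lemma}

\begin{proof}
We have $|1/f'|\lesssim\e^{-r}(1-|\zeta|)^{r-1}$ and $|w/f'|\lesssim1$. So
\eqref{invert}, \eqref{toep} and \eqref{weight} give the first bound and
$|wf|_{9/2}\la1$. Hence $\|f\|_{H^4(\D)}+\|df^{(5)}\|_{L^2(\D)}\la1$. As in
\eqref{Yemb}, this implies $f''+c_f=\OO_3(d)$ and $|f'-c_fZ|\la|w|^{2-a}$.
\end{proof}

It follows that $1/f'=\OO_4(d^{-1})$ and that
$\|v\|_{m+1,r}\la\|v\|_{0,r}+\|\nabla v\|_{m,r-2}$ for $m\le4$.

By Koebe's theorem,
$\operatorname{dist}(f(\zeta),\partial\Omega)\gtrsim(1-|\zeta|)d(\zeta)$. The image
of the radial segment from $\zeta$ to $\T$ has length
$\lesssim(1-|\zeta|)d(\zeta)$. Thus the admissible domains are John domains with a
uniform constant. On such domains the Poincar\'e inequality and Korn's inequality
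\[
\inf_{M^T=-M}\|\nabla v-M\|_2\lesssim\|\nabla v+\nabla v^T\|_2
\]
hold uniformly \cite{DRS}, and so does the embedding $W^{1,4}\subset L^\infty$.

Fix a symmetric cutoff $\chi\ge0$, $\chi\not\equiv0$, supported near $f_*(0)$. Let
$\mathcal S(F,G)$ be the solution $v$ of
\[
\chi v-\dv(\Sigma(v)+G)=F,\qquad(\Sigma(v)+G)n=0.
\]
By the Lax--Milgram lemma,
$\|\mathcal S(F,G)\|_{H^1(\Omega)}\lesssim\|F\|_2+\|G\|_2$.

\begin{lemma}[Elliptic estimates]\label{lem:ell}
Let $f$ be admissible.
\begin{enumerate}
\item[(a)] If $v$ solves \eqref{static} and $E=\|\nabla v\|_2+\|P\|_{4,0}$, then
\begin{gather*}
\|k\|_{H^1(\D)}+\|\nabla v\|_4\la E+\|F\|_2,\\
\|k\|_{H^2(\D)}\la E+\|F\|_{1,0},\qquad\|k\|_\Y\la E+\|F\|_{3,0}.
\end{gather*}
\item[(b)] If $\dv(\Sigma(v)+G)=F$ and $(\Sigma(v)+G)n=0$, then for $m=1,2$,
\[
\|\nabla v\|_{m,r}\la\|\nabla v\|_{0,r}+\|G\|_{m,r}+\|F\|_{m-1,r-2}.
\]
\item[(c)] If $v=0$ on $\T$, then
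$\|v\|_{m+1,r}\lesssim\|\bar\partial_\zeta v\|_{m,r-1}$. The same holds with
$\partial_\zeta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\mathcal X$ be $H^1(\D)$, $H^2(\D)$ or $\Y$, and let $E'$ be the
corresponding right-hand side. Let $h_0$ be the Cauchy transform on $\D$ of
$\bar\partial_\zeta h=\frac12F\bar f'$. Both this transform and $\K$ map $H^m(\D)$
to $H^{m+1}(\D)$. The former commutes with multiplication by $Z$ and $Z^2$ up to
polynomials. For the latter, the weights $w$ and $w^2$ are handled by
\eqref{weight} and $T_{w^j}\K G=\K[\bar w^jG]$. Therefore $\PP$ is uniformly bounded
on $\mathcal X$, and $h_0$ and $\K[\bar\zeta FJ]$ have norm $\la E'$ in
$\mathcal X$.

The function $k_1=k-f'h_0$ is holomorphic, and $\|k_1\|_{L^2(\D)}\lesssim E'$. Since
$\K[f'\overline{k_1/f'}]=T_{k_1/f'^2}\,q$, identity \eqref{stress} becomes
\begin{equation}\label{k1}
\theta k_1+\theta\bigl(\zeta T_{k_1/f'^2}\,q\bigr)'
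=\PP\Bigl[\frac2\nu f'P-2\theta f'\re h_0\Bigr]-\K[\bar\zeta FJ].
\end{equation}
The right-hand side has norm $\la E'$ in $\mathcal X$. Suppose that
$|k_1|\la E'(1-|\zeta|)^{-r}$. By \eqref{toep} and \eqref{adm}, the second term on
the left then has norm $\la E'$ in $H^{2-r}(\D)$.

The $L^2$ bound allows $r=1$, which gives the $H^1$ estimate. That estimate allows
$r=1/4$. When $\mathcal X\subset H^2$ we deduce $\|k_1\|_\infty\la E'$, and then
$r=0$ gives the $H^2$ estimate. Finally, \eqref{weight} and \eqref{toep} bound
$w^jT_{k_1/f'^2}\,q$ and $\e^jT_{k_1/f'^2}\,q$ in $H^{5/2+j}(\T)$ for $j\le2$. This
gives the estimate in $\Y$.

Next, $\|h\|_4^4\simeq\int_\D|k|^4d^{-2}\la\|k\|_{H^1(\D)}^4$, which controls
$\sigma$ and $\partial v$ in $L^4$. Because of the boundary condition,
\[
4\partial(1_\Omega\bar\partial v)=1_\Omega F-2\bar\partial(1_\Omega\sigma)
\quad\text{in }\mathbb C.
\]
The bounds for the Beurling and Cauchy transforms then give
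$\|\bar\partial v\|_4\lesssim\|\sigma\|_4+\|F\|_2$.

(b) Rescale $\D\cap B(\zeta,d(\zeta)/10)$ and its image by the factors
$d(\zeta)^{-1}$ and $d(\zeta)^{-2}$. The rescaled maps are uniformly bi-Lipschitz
and bounded in $C^2$. Their third derivatives are $\la1$ by Lemma~\ref{lem:f}. We
subtract from $v$ its local mean and apply the local $H^{m+1}$ estimate for the
traction problem \cite{ADN}. For $m=1$ the constant is uniform. For $m=2$,
differentiating the equation once shows that it is linear in the $C^3$ bound.
Summing over a cover of bounded overlap gives (b).

(c) By Hardy's inequality and integration by parts,
\[
\|d^{-1}Z^{-r}v\|_{L^2(\D)}\lesssim\|\nabla_\zeta(Z^{-r}v)\|_{L^2(\D)}
=2\|Z^{-r}\bar\partial_\zeta v\|_{L^2(\D)}.
\]
Higher derivatives follow from the rescaled local estimates for the Dirichlet
problem $\Delta v=4\partial_\zeta\bar\partial_\zeta v$. Conjugation gives the
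statement for $\partial_\zeta$.
\end{proof}

We return to a solution whose map $f$ is admissible. By Proposition~\ref{prop:q},
the inversion formula for $\TT$ and \eqref{toep},
\begin{equation}\label{b}
|\TT b_+|_{m+3/2}+\e^r|b|_{m+1/2+r}\lesssim\|u\|_\infty+\|\fa\|_{H^m(\D)},
\qquad0\le r\le1.
\end{equation}

\begin{prop}[The curvature equation at top order]\label{prop:top}
We have
\[
\Bigl|(\partial_t+b\partial_\xi)\Lambda^{9/2}q-\frac{\Lambda^{9/2}\K[pJ]}{\lambda+1}\Bigr|_0
\la\|u\|_\infty+\|\fa\|_{H^3(\D)}+\e^{-1/2}\|\fa\|_{H^1(\D)}.
\]
\end{prop}

\begin{proof}
Let $s=11/2$. We write $\equiv$ for equality up to a term whose $L^2(\T)$ norm is
$\la$ the right-hand side. For $j,m\ge0$, Taylor's formula gives
\begin{equation}\label{symb}
|(j-m)_+^s-j^s|\lesssim mj^{s-1},\qquad
|(j-m)_+^s-j^s+smj^{s-1}|\lesssim m^2j^{s-2}.
\end{equation}
The first bound also holds with $s-1$ in place of $s$. The Taylor coefficients of
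$f$ satisfy $\sum m^3|f_m|\lesssim|f|_{7/2+a}\la1$. Put
$\mathcal L=\bar f_\xi\Lambda^s-is\bar f_{\xi\xi}\Lambda^{s-1}$. For holomorphic
$F$, Young's inequality gives
\[
|\Lambda^s\TT F-\mathcal LF|_0\la|F|_{7/2},\qquad
|\bar f_\xi\Lambda^{s-1}F|_0\la|\TT F|_{9/2}+|F|_{7/2}.
\]
Moreover, the two expressions
\[
(j+m)^s-j^s-m^s-sj^{s-1}m-sjm^{s-1},\qquad(j+m)^{s-1}-j^{s-1}-m^{s-1}
\]
are $O(j^{s-2}m^2+j^2m^{s-2})$. With \eqref{b} and Lemma~\ref{lem:f}, these facts
give $\mathcal L(b_+f)\equiv b_+\mathcal Lf+f\mathcal Lb_+$. By
Proposition~\ref{prop:q}, this means that
\[
\Lambda^s\TT(b_+f)\equiv-ib_+\Lambda^sq-\tfrac14f\Lambda^{s-1}\K\bar\fa.
\]
By \eqref{symb}, $\Lambda^s(\bar b_+q)\equiv\bar b_+\Lambda^sq$. By \eqref{stress},
\[
|\K[\sigma J]|_{9/2}=|T_{f'}\K[f'\sigma]|_{9/2}\lesssim\|\fa\|_{H^3(\D)}.
\]
After applying $\Lambda^{9/2}$ to \eqref{qeq}, it only remains to show that
$\Lambda^{9/2}\K[f\bar\fa]\equiv f\Lambda^{9/2}\K\bar\fa$.

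Write $\bar\fa=\sum_j\alpha_j(r)e^{ij\xi}$ in polar coordinates. The difference of
the two sides is
\[
2\sum_{j\in\mathbb Z,\,m\ge0}f_m\zeta^{j+m}\int_0^1\alpha_j(r)
\bigl[(j+m)_+^{9/2}r^{j+2m}-j_+^{9/2}r^j\bigr]\,r\,dr.
\]
The norm of the bracket in $L^2(r\,dr)$ is $O(mj^3)$ if $m\le j$, and $O(m^4)$ if
$m>j$. So the difference has norm
$\lesssim|f|_2\|\fa\|_{H^3(\D)}+|f|_4\|\fa\|_{H^1(\D)}$, and
$|f|_4\la\e^{-1/2}$.
\end{proof}

\section{The density profile}\label{sec:profile}

Let $W=X+iY\in\overline\HH$. In the variable $W=w/\ell$, the logarithm of the
density will be described by the solution of
\begin{equation}\label{profile}
W\cdot\nabla_W\Phi+\theta\,\frac{X(X+2)}{|W+1|^2}\,\partial_X\Phi
=\re\frac1{W+1}-1,\qquad\Phi(0)=0.
\end{equation}
In this section $\theta,a\in[0,1]$ are independent parameters, and all constants
are absolute.

\begin{lemma}[The profile]\label{lem:Phi}
Equation \eqref{profile} has a solution that is smooth in $(W,\theta)$, even in
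$Y$, and satisfies
\[
\bigl|\Phi+\log|W+1|\bigr|\le C,\qquad|\nabla_W^j\Phi|\le C_j|W+1|^{-j}\quad(j\ge1).
\]
\end{lemma}

\begin{proof}
The vector field in \eqref{profile} is tangent to $\partial\HH$. Its backward flow
satisfies $|W(s)|\le e^{-s}|W(0)|$, and its linearization at the origin has
eigenvalues $1$ and $1+2\theta$. Hence all derivatives of the backward flow decay
exponentially, locally uniformly. We define $\Phi$ by integrating the right-hand
side along this flow.

For $|W|\ge1$, in the coordinates $(\log|W|,\arg W)$, the field is
$(1,0)+O(|W|^{-1})$ and the right-hand side is $-1+O(|W|^{-1})$, with all their
derivatives. These errors are integrable along the flow. So $\Phi+\log|W|$ is
bounded, with all its derivatives in those coordinates.
\end{proof}

For $\eta\in\HH$ define
\[
M(\eta)=\int_\HH\frac{\Psi(W)}{(\eta+\bar W)^5}\,dA(W),\qquad
\Psi=\frac{e^{a\Phi}-1}{a}\,|W+1|^2,
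\]
with $\Psi=\Phi|W+1|^2$ when $a=0$. By Cauchy's theorem in the variable $Y$, adding
a quadratic polynomial to $\Psi$ does not change $M$.

\begin{prop}[Sign of the moment]\label{prop:sign}
The function $M$ extends to $\overline\HH$, with $|M'|\le C$ and
$|M(\eta)|\le C(1+|\eta|)^{-1/2}$. There is $m_0>0$ such that $M(0)\le-2m_0$
whenever $a$ and $1-\theta$ are small enough.
\end{prop}

\begin{proof}
Integration by parts in $Y$ gives
\[
M(\eta)=\frac1{24}\int_\HH\frac{\partial_Y^4\Psi}{\eta+\bar W}\,dA,
\]
and a similar formula for $M'$ with $\partial_Y^5\Psi$. By Lemma~\ref{lem:Phi},
$|\partial_Y^j\Psi|\le C|W+1|^{2-j}$ for $j=4,5$. This proves the bounds, and shows
that the real number $M(0)$ is continuous in $(\theta,a)$. It remains to prove that
$M(0)<0$ for $\theta=1$ and $a=0$.

In that case \eqref{profile}, multiplied by $|W+1|^2$, reads
\[
W\cdot\nabla_W\Psi-2\Psi+\partial_X\bigl(X(X+2)\Phi\bigr)=X+1-|W+1|^2.
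\]
We integrate against $(\eta+\bar W)^{-5}$ with $\eta>0$. There are no boundary
terms, and the right-hand side contributes nothing. We obtain
\begin{equation}\label{Mid}
M(\eta)+\eta M'(\eta)=-5\int_0^\infty X(X+2)\,I(X,\eta)\,dX,\qquad
I(X,\eta)=\int_{\mathbb R}\frac{\Phi(X+iY)}{(\eta+X-iY)^6}\,dY.
\end{equation}

Write the backward orbit of $W$ as $(x-l+iY)/l$, with $l=e^s\ge1$ and $x=x(l)$.
Then $x(1)=X+1$ and $dx/dl=(l^2+Y^2)/(x^2+Y^2)$. With $y=Y^2$, this integrates to
\begin{equation}\label{cubic}
x^3+3y(x-x_1)=x_0^3,\qquad x_0^3=l^3+(X+1)^3-1,\quad x_1=l+X,
\end{equation}
and we have
\begin{equation}\label{Phiint}
\Phi(W)=\int_1^\infty\Bigl(\frac{x}{x^2+y}-\frac1l\Bigr)dl.
\end{equation}
Fix $X>0$ and $l>1$, so that $0<x_0<x_1$, and regard $x$ as a function of $y$.

A positive function on $(0,\infty)$ is a complete Bernstein function if it extends
holomorphically to $\mathbb C\setminus(-\infty,0]$ with nonnegative imaginary part
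in the upper half-plane. If $\phi$ is such a function, then so is $y/\phi$, and
$1/\phi=c+\int_{[0,\infty)}(y+r^2)^{-1}dm(r)$ for some $c\ge0$ and some positive
measure $m$ \cite[Chapters 6 and 7]{SSV}.

We claim that $x$ is a complete Bernstein function. A double root of
\eqref{cubic} satisfies $y=-x^2$ and $-2x^3+3x_1x^2-x_0^3=0$. This last cubic is
negative at $0$ and positive at $x_1$, so it has three real nonzero roots. Thus all
branch points lie on the negative axis, and $x$ extends to
$\mathbb C\setminus(-\infty,0]$. By \eqref{cubic}, $x\ne x_1$, and $x$ can be real
only when $y$ is real. Finally, $dx/dy=(x_1-x)/(x^2+y)>0$ for $y>0$. This proves
the claim.

Consequently $x+y/x$ is a complete Bernstein function. Its reciprocal is bounded at
$y=0$ and vanishes at infinity. Hence
\[
\frac{x}{x^2+Y^2}=\int_{(0,\infty)}\frac{dm_{X,l}(r)}{Y^2+r^2}
\]
for a nonzero positive measure $m_{X,l}$. The integrand in \eqref{Phiint} is
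$O(|W|/l^2)$, so Fubini's theorem and the residue at $Y=ir$ give
\[
I(X,\eta)=\int_1^\infty\int_{(0,\infty)}\frac{\pi\,dm_{X,l}(r)}{r(\eta+X+r)^6}\,dl.
\]
This is positive and decreasing in $\eta$. Letting $\eta\to0$ in \eqref{Mid} gives
$M(0)<0$.
\end{proof}

\section{Control of the solution}\label{sec:boot}

We write the density as
\begin{equation}\label{rho}
\rho=e^{2\Theta/\nu},\qquad\Theta=\Phi(w/\ell)+\log(\e_0/\ell)+R,
\end{equation}
so that $\rho^\gamma=e^{a\Theta}$. We also put $k_*=k(1)$, which is real by
symmetry. The initial domain and density are defined by
\[
f(\cdot,0)=f^0:=f_*-\e_0w,\qquad R(\cdot,0)=0.
\]
The map $f^0$ is univalent, since its derivative $w+\e_0$ has positive real part.
It is admissible with $\e=\ell=\e_0$, and $q^0=\K[|w+\e_0|^2]$ is a polynomial of
degree one.

\begin{lemma}[Initial velocity]\label{lem:data}
There is a smooth symmetric compatible initial velocity such that, at $t=0$,
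\[
\|u\|_2+\|u_1\|_2\la1,\qquad\|u_2\|_2\le\e_0^{-1/10},\qquad|k_*+2|\le1/10.
\]
\end{lemma}

\begin{proof}
Let $\phi=(f^0)^{-1}$. Let $\chi_1$ be a radial cutoff on $\D$ that vanishes near
$0$ and equals $1$ for $|\zeta|\ge1/2$. Define
\[
U=\Bigl(1-\frac\theta2\Bigr)\phi-\frac\theta2z\overline{\phi'}
+\frac\theta2\chi_1\bar\psi,\qquad
\psi=\frac1\zeta+\frac{f^0(1/\zeta)}{w+\e_0}.
\]
Where $\chi_1=1$, the function $h$ associated with $(U,0)$ is $2\phi'$. On the
boundary, $U=\phi$. By Lemma~\ref{lem:cx}, $U$ solves \eqref{static} with $P=0$ and
$k(1)=2$. Its force is supported in $|\zeta|\le1/2$, and has uniformly bounded
derivatives. Also $\|U\|_2\lesssim1$, and so $\|U\|_{H^1(\Omega_0)}\lesssim1$.

Given a symmetric field $V$ with $\|V\|_2\le1$, let
\[
u[V]=\mathcal S(-\rho V,-p\,\mathrm{Id})+c\,U.
\]
The real constant $c$ is fixed so that $k_*=-2$ for $V=0$. We have
$\rho^{\pm1},p=\OO_4(1)$. Thus Lemma~\ref{lem:ell}(a) gives $|c|\la1$, and shows
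that $V\mapsto\nabla u[V]\in L^4$ has size and Lipschitz constant $\la1$.

Let $m=\e_0^{-1/10}$, and let $\tilde V$ solve
\[
m\tilde V=\dv(\Sigma(\tilde V)+G_1),\qquad(\Sigma(\tilde V)+G_1)n=0,
\]
where $G_1$ is computed from $u[V]$. The energy estimate is
$m^{1/2}\|\tilde V\|_2+\|\nabla\tilde V\|_2\lesssim\|G_1\|_2$. Hence
$V\mapsto\tilde V$ is a contraction of the unit ball. Its fixed point satisfies
$\|V\|_2\la m^{-1/2}$ and $\|V\|_{H^1(\Omega_0)}\la1$. Both $V$ and $u=u[V]$ are
smooth, by elliptic regularity applied to the two equations in turn.

For this velocity, $u_1=V+V_1$, where $V_1$ has compact support in $\Omega_0$ and
$\|V_1\|_{H^2}\la1$ by interior regularity. So the boundary conditions in
\eqref{hier} hold for $j=0,1$, and $\rho u_2=mV+\dv\Sigma(V_1)$ has norm
$\la m^{1/2}$. The contribution of $V$ to $k$ is $\la m^{-1/2}$ in $H^1(\D)$ and
$\la1$ in $H^2(\D)$. By interpolation, $|k_*+2|\la m^{-1/4}$.

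For $j\ge2$, the highest normal derivative in the $j$th condition is
\[
\rho^{-j}\bigl(\mathrm{Id}+(\lambda+1)n\otimes n\bigr)^{j+1}\partial_n^{2j+1}u,
\]
and this matrix is invertible. So all remaining conditions can be met by
prescribing successively the normal derivatives of orders $5,7,\dots$ By Borel's
lemma, this is done by a smooth symmetric correction that vanishes to order five
on the boundary and is arbitrarily small in $C^4$. It preserves the first two
conditions and the stated bounds.
\end{proof}

Let $[0,T)$ be the maximal interval of existence of the solution with these data.
It is symmetric by uniqueness. In the rest of this section we work on an interval
$[0,t_1]\subset[0,T)$ on which $f$ is admissible and
\begin{equation}\label{boot}
\begin{gathered}
|\dot\e+1|\le\tfrac12,\qquad|k_*+2|\le\tfrac12,\qquad
\|\sqrt\rho\,u_2\|_2\le\e^{-3/4},\\
\|R\|_\infty\le1,\qquad\|\nabla_\zeta R\|_{3,-3/4}\le\e^{-a}.
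\end{gathered}
\end{equation}
In particular, $\rho^{\pm1},p=\OO_4(1)$, and integrals in $t$ are comparable to
integrals in $\e$. We shall improve all of these assumptions. Set
\[
N=\e^{-1/2}+\|u_1\|_{3,0}.
\]
The letter $\fn$ denotes any nonnegative function of time with
$\fn\la\e^{-1/4}N$.

\begin{lemma}[The acceleration]\label{lem:acc}
We have
\[
\|u\|_\infty+\|\nabla u\|_4\la1,\qquad\|u_1\|_{1,0}\la\e^{-1/4},\qquad
\|u_1\|_{2,0}+\|u_2\|_2\la\e^{-1/2},
\]
and $\int_0^{t_1}\fn\,dt\lesssim\e_0^{1/8}$.
\end{lemma}

\begin{proof}
Since $\frac d{dt}\|\sqrt\rho\,u_j\|_2\le\|\sqrt\rho\,u_{j+1}\|_2$, we have
$\|u\|_2+\|u_1\|_2\la1$. Testing \eqref{hier} for $j=0$ with $u$ gives
$\|\nabla u\|_2\la1$. Then Lemma~\ref{lem:ell}(a),(b) gives
\[
\|u\|_\infty+\|\ZZ\|_4+\|\ZZ\|_{1,-1}\la1,\qquad\|G_1\|_2\la1,\qquad
\|\ZZ\|_6\la\e^{-1/3}.
\]
Testing \eqref{hier} for $j=1$ with $u_1$ gives
\begin{equation}\label{u1}
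\|u_1\|_{H^1(\Omega_t)}^2\la1+\|u_2\|_2.
\end{equation}
Hence, by Lemma~\ref{lem:ell}(b),
\[
\|\ZZ\|_{2,0}\la\e^{-1}+\|u_1\|_{1,-2}\la\e^{-1},\qquad\|G_1\|_{1,-1}\la\e^{-1}.
\]
We split $u_1=\mathcal S(\chi u_1-\rho u_2,0)+\mathcal S(0,G_1)$. Applying
Lemma~\ref{lem:ell}(a) to the first term and Lemma~\ref{lem:ell}(b) to the second,
we get $\|\nabla u_1\|_4\la\e^{-1}$. Thus $\|G_2\|_2\la\e^{-1}$. Testing
\eqref{hier} for $j=2$ with $u_2$ now gives
\[
\frac d{dt}\int\rho|u_2|^2\la\int\rho|u_2|^2+\e^{-2},
\qquad\text{so}\qquad\|u_2\|_2\la\e^{-1/2}.
\]

By \eqref{u1}, $\|u_1\|_{1,0}\la\e^{-1/4}$. Lemma~\ref{lem:ell}(b) then gives
$\|\ZZ\|_{2,-1}\la\e^{-1/4}$, whence $\|G_1\|_{2,-2}\la\e^{-1/2}$. Applied to $u_1$,
the same lemma gives
\[
\|u_1\|_{2,0}\la\e^{-1/2},\qquad N\la\e^{-1/2}+\|d^4\nabla u_2\|_2.
\]

To bound the last term, let $z_0=f(1,t)$. This is a particle, because $b(0)=0$.
Put $\omega=(|z-z_0|^2+\e^4)^{1/2}$. Integrating \eqref{taylor} shows that
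\begin{equation}\label{dist}
\omega\simeq d^2.
\end{equation}
Moreover, $|\nabla\omega|\le1$, $|D_t\omega|\la1$, and
\[
\|\omega G_2\|_2\lesssim\|d\ZZ\|_\infty\bigl(\|\nabla u_1\|_2+\|\ZZ\|_4^2\bigr)
\la\e^{-1/2}.
\]
We test \eqref{hier} for $j=2$ with $\omega^2u_2$ and apply Korn's inequality to
$\omega u_2$. For some $c>0$ this gives
\[
\frac d{dt}\int\rho\omega^2|u_2|^2+c\|\omega\nabla u_2\|_2^2
\la\|u_2\|_2^2+\|\omega G_2\|_2^2\la\e^{-1}.
\]
Hence $\int_0^tN^2\la\e_0^{-1/5}$. Consider an interval on which $\e$ is comparable
to a dyadic number $e$. By the Cauchy--Schwarz inequality, the integral of $\fn$
over it is $\lesssim e^{1/4-C_0a}\e_0^{-1/10}$. Summing over $e\lesssim\e_0$ ends
the proof.
\end{proof}

Since $\|\fa\|_{H^m(\D)}\la\|u_1\|_{m,0}$ for $m\le3$, estimate \eqref{b} and
Lemma~\ref{lem:ell}(a) give
\begin{equation}\label{bk}
\begin{gathered}
\|b\|_\infty\la\e^{-1/2},\qquad\|b_\xi\|_\infty\la\e^{-3/4},\qquad|b|_{7/2}\la N,\\
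\|k\|_{H^1(\D)}+\|k\|_\infty\la1,\qquad\|k\|_{H^2(\D)}\la\e^{-1/4},\qquad
\|k\|_\Y\la N.
\end{gathered}
\end{equation}
Here the bound for $\|k\|_\infty$ follows by interpolation.

\begin{lemma}[The metric at the tip]\label{lem:metric}
We have $|k_*+2|\le1/4$ and $|\dot\e+1|\le1/4$.
\end{lemma}

\begin{proof}
Let $V(\xi,t)=u(f(e^{i\xi},t),t)$. Then $V_\xi=\frac12i\zeta k$ by
Lemma~\ref{lem:cx}, and $V_t=u_1-bV_\xi$. So $\|V\|_{C^{2-a}}\la\e^{-1/4}$ and
$\|V_t\|_\infty\la\e^{-1/2}$. While $\e$ decreases by a factor of at most two, $V$
changes by $\la\e^{1/2}$. By interpolation, $V_\xi$ changes by $\la\e^{1/8}$. Summing
over these intervals gives $|k_*(t)-k_*(0)|\lesssim\e_0^{1/10}$.

Differentiating \eqref{kin}, we find
\begin{equation}\label{ft}
f_t'=\tfrac12k+i\bar\zeta(bf_\xi)_\xi\quad\text{on }\T.
\end{equation}
At $\zeta=1$ this reads $\dot\e=\frac12k_*-b_\xi(0)\e$. The last term is
$\la\e^{1/4}$ by \eqref{bk}.
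\end{proof}

In the disk, the particles move with the velocity $\beta=(u-f_t)/f'$, which is
tangent to $\T$. Let $K=-k_*/(2c_f)\in[\frac12,2]$ and $x=\re Z$, and put
\[
\beta^\flat=-\theta K\,\frac{x^2-\ell^2}{d^2}.
\]

\begin{lemma}[The flow near the tip]\label{lem:flow}
We have
\[
h=-2K/Z+\OO_4(N),\qquad\beta=\beta^\flat+\OO_4(Nd),\qquad|\dot\ell+K|\la N\e.
\]
\end{lemma}

\begin{proof}
By \eqref{bk} and \eqref{Yemb}, $k=k_*+\OO_4(Nd)$. With Lemma~\ref{lem:f}, this
gives the formula for $h=k/f'$. The harmonic extension of $b$ has norm $\la N$ in
$H^4(\D)$ and vanishes at $1$. Hence $bf_\xi$ is the trace of a function
$\OO_4(Nd^2)$.

By \eqref{ft}, the holomorphic function $f_t'-\frac12k_*$ has the same trace as a
function $\OO_3(Nd)$. Lemma~\ref{lem:ell}(c), applied to their difference, gives
\[
f_t'=\tfrac12k_*+\OO_3(Nd).
\]
Evaluating this identity and its derivative at $1$, we get
$|\dot\e-\frac12k_*|\la N\e$ and $|\dot c_f|\la N$. This proves the bound for
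$\dot\ell$.

Since $\partial u=\frac12h-\frac\theta2\re h+\frac p{2\nu}$ in $\Omega_t$,
\[
\partial_\zeta(u-f_t)=\theta Kc_f\,x/\bar Z+\OO_3(Nd)
=\partial_\zeta(c_fZ\beta^\flat)+\OO_3(Nd).
\]
On $\T$ we have $u-f_t=bf_\xi$ and $x-\ell=|w|^2/2$. So
$u-f_t-c_fZ\beta^\flat$ has the same trace as a function $\OO_4(Nd^2)$. By
Lemma~\ref{lem:ell}(c), it is itself $\OO_4(Nd^2)$. It remains to divide by $f'$.
\end{proof}

\begin{lemma}[Stability of the profile]\label{lem:R}
We have
\[
|R|+d^{3/4}|\nabla_\zeta R|\lesssim\e_0^{1/8},\qquad
\|\nabla_\zeta R\|_{3,-3/4}^2\lesssim\log(1/\e).
\]
\end{lemma}

\begin{proof}
Let $\mathcal D=\partial_t+\beta\cdot\nabla_\zeta$. The continuity equation reads
\[
\mathcal D\Theta=-\tfrac12(\re h+p)=K\re(1/Z)+\OO_4(N).
\]
If we had $\beta=\beta^\flat$ and $\dot\ell=-K$, equation \eqref{profile} would say
exactly that $\mathcal D(\Theta-R)=K\re(1/Z)$. Lemmas~\ref{lem:Phi}
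and~\ref{lem:flow} therefore give $\mathcal DR=\OO_4(N)$. Thus
$\|\mathcal DR\|_{4,1/4}\le\fn$, and $|R|\lesssim\e_0^{1/8}$.

Let $\psi=|w|/(\ell+|w|)$. The field $\beta^\flat$ does not decrease $|w|$. A direct
computation and Lemma~\ref{lem:flow} give
\begin{gather*}
\mathcal D\psi\ge\frac{K|w|}{(\ell+|w|)^2}-\fn,\qquad
\mathcal D\log d=-\frac Kd+O\Bigl(\frac{|w|}{d^2}+\fn\Bigr),\\
\nabla_\zeta\beta=\begin{pmatrix}2\theta K/d&0\\0&0\end{pmatrix}
+O\Bigl(\frac{|w|}{d^2}+\fn\Bigr).
\end{gather*}
We use the weight $\tilde d=de^{-L\psi}\simeq d$. The constant $L$ is so large that
the term $-L\mathcal D\psi$ absorbs all the errors $O(|w|/d^2)$ below. The displayed
matrix is nonnegative, and so
\[
\mathcal D\bigl(\tilde d^{3/4}|\nabla_\zeta R|\bigr)
\le\fn\bigl(1+\tilde d^{3/4}|\nabla_\zeta R|\bigr).
\]
This proves the gradient bound. In particular,
$\|\nabla_\zeta R\|_{0,-3/4}^2\lesssim\log(1/\e)$ and
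$\|\nabla_\zeta R\|_{0,-1/4}^2\lesssim\e^{-1}$.

Next, let $E=\int_\D\tilde d^{11/2}|\nabla_\zeta^4R|^2$, and let $E_1$ be the same
integral with the additional factor $K/d$. In $\dot E$, the weight contributes
$-\frac{11}2E_1$ and the divergence of $\beta$ at most $2E_1$. The displayed matrix
enters the commutator with a favorable sign. Since
$|\nabla_\zeta^j\beta^\flat|\lesssim d^{-j}$, we obtain
\[
\dot E+\tfrac72E_1\lesssim E_1^{1/2}\|\nabla_\zeta R\|_{2,-1/4}
+\fn\bigl(1+\|\nabla_\zeta R\|_{3,-3/4}^2\bigr).
\]
Interpolation on the rescaled sets gives, for any $c>0$,
\[
\|\nabla_\zeta R\|_{2,-1/4}^2\le cE_1+C_c\,\e^{-1},\qquad
\|\nabla_\zeta R\|_{3,-3/4}^2\lesssim E+\log(1/\e).
\]
Hence $\dot E\lesssim\e^{-1}+\fn(E+\log(1/\e))$, and $E\lesssim\log(1/\e)$.
\end{proof}

We now isolate the effect of the pressure on $q$. The coordinate
$\eta=2(1-\zeta)/(1+\zeta)=w+O(w^2)$ maps $\D$ onto $\HH$. Let $\chi_0(\eta)$ be a
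radial cutoff with compact support, equal to $1$ for $|\eta|\le1$. Define
\[
G(\eta,t)=(\e_0/\ell)^ae^{a\Phi(\eta/\ell)}|\eta+\ell|^2,\qquad
\Gamma=\chi_0\,(1+\eta/2)^2G,
\]
and
\[
A(t)=c_f^2e^{aR(1,t)}\in[\tfrac12,2],\qquad
q^\flat=\frac1{\lambda+1}\int_0^tA\,\K\Gamma\,dt'.
\]

\begin{lemma}[Decomposition of $q$]\label{lem:dec}
We have
\[
|q-q^0-q^\flat|_{9/2}+|q^\flat|_4+|f-f^0|_3\lesssim\e_0^{1/8},\qquad
|q|_{9/2}\lesssim(\e_0/\e)^a.
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:Phi}, $|\nabla_\zeta^j\Gamma|\lesssim(\e_0/d)^ad^{2-j}$. Therefore
\[
|\K\Gamma|_{9/2}+|w\K\Gamma|_{11/2}\lesssim(\e_0/\e)^a\e^{-1},\qquad
|\K\Gamma|_4\la\e^{-1/2}.
\]
Integrating in time,
$|q^\flat|_{9/2}+|wq^\flat|_{11/2}\lesssim(\e_0/\e)^a$ and
$|q^\flat|_4\lesssim\e_0^{1/3}$. Since $b(0)=0$, we have
$|b|\lesssim\|b_\xi\|_\infty|w|$, and so
$|b\,\partial_\xi\Lambda^{9/2}(q^0+q^\flat)|_0\le\fn$.

By Lemma~\ref{lem:R}, $R-R(1)=\OO_4(d^{1/4})$. Together with
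Lemma~\ref{lem:f}, this gives $\rho^\gamma J-A\Gamma=\OO_4(d^{9/4})$. This function
has norm $\la\e^{-3/4}$ in $H^4(\D)$. Also $\K[p_eJ]=p_eq$.
Proposition~\ref{prop:top} now yields
\[
\bigl|(\partial_t+b\partial_\xi)\Lambda^{9/2}(q-q^0-q^\flat)\bigr|_0\le\fn.
\]
As $\|b_\xi\|_\infty\le\fn$, the $L^2$ estimate for this transport equation bounds
the nonzero modes of $q-q^0-q^\flat$. The zero mode of $q$ is $|\Omega_t|/\pi$,
whose derivative is $\la1$. This proves the claims about $q$.

Finally, by \eqref{invert},
\begin{equation}\label{split}
f=\bigl[f(0)+\zeta T_{1/f'}q^0\bigr]+\zeta T_{1/f'}(q-q^0).
\end{equation}
The bracket is a quadratic polynomial. It depends smoothly on $f'(0)$ and $f''(0)$,
and it equals $f^0$ when $f=f^0$. By \eqref{kin} and \eqref{bk},
$\|f_t\|_\infty\la\e^{-1/2}$, so the coefficients of the bracket differ from those
of $f^0$ by $O(\e_0^{1/3})$. By \eqref{toep}, the last term of \eqref{split} is
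$O(|q-q^0|_4)$ in $H^3(\T)$.
\end{proof}

\section{Blow-up of the density}\label{sec:end}

It remains to show that the boundary does not touch itself before $\e$ vanishes.
This is where the sign of $M(0)$ is used.

\blowup*

\begin{proof}
At $t=0$, the last two inequalities of \eqref{adm} and those of \eqref{boot} are
strict, by Lemma~\ref{lem:data}. For $\dot\e$ we use \eqref{ft} and the bound for
$b_\xi$, which at $t=0$ needs only the elliptic estimates.
Lemmas~\ref{lem:acc}--\ref{lem:dec} improve all of these inequalities when $\e_0$
is small. By continuity they hold on $[0,T)$. In particular, $T\le2\e_0$. Since
$\|f_t\|_\infty$ is integrable and $|f|_3$ is bounded, $f$ has a limit in
$C^2(\overline\D)$ as $t\to T$.

\emph{The contribution of the pressure.} Fix $t<T$. In this step $\e$, $c_f$ and
$\ell_t$ are taken at time $t$, while $\ell$ and $A$ depend on the integration
variable $t'$. By \eqref{taylor},
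\[
\Bigl|\frac1{f'}-\frac1{c_f(\eta+\ell_t)}\Bigr|\lesssim(1-|\zeta|)^{-1/2}.
\]
So \eqref{split}, \eqref{toep} and Lemma~\ref{lem:dec} give $f=f_1+f_2+f_3$, where
$f_1$ is the polynomial in \eqref{split},
\[
f_2=c_f^{-1}\zeta T_{1/(\eta+\ell_t)}q^\flat,\qquad|f_3|_{7/2}\lesssim\e_0^{1/8}.
\]
All three functions have real Taylor coefficients.

Changing variables to $\HH$, for any function $F$ we have
\[
\zeta\K F=\frac1\pi\int_\HH\frac{F\,(1+W/2)^{-2}}{\eta+\bar W}\,dA(W)+\text{constant}.
\]
Hence, up to a constant,
\[
f_2=\frac1{\pi c_f(\lambda+1)}\int_0^tA\int_\HH
\frac{\chi_0(W)G(W,t')}{(\eta+\bar W)(\ell_t+\bar W)}\,dA(W)\,dt'.
\]
We differentiate three times in $\eta$. For $|\eta|\le1/2$, removing $\chi_0$ then
costs $O(\e_0)$. We use the identity
\[
\frac1{(\eta+\bar W)^4(\ell_t+\bar W)}=4\int_0^1\frac{r^3\,dr}{(\eta_r+\bar W)^5},
\qquad\eta_r=r\eta+(1-r)\ell_t,
\]
and rescale $W$ by $\ell$. The result is
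\begin{equation}\label{third}
\partial_\eta^3f_2=-\frac{24}{\pi c_f(\lambda+1)}\int_0^1r^3\,\mathcal I(\eta_r)\,dr
+O(\e_0),
\end{equation}
where
\[
\mathcal I(\eta)=a\int_0^tA\Bigl(\frac{\e_0}\ell\Bigr)^a
M\Bigl(\frac\eta\ell\Bigr)\frac{dt'}\ell.
\]

Let $D=|\eta|+\e$. By Proposition~\ref{prop:sign}, there is an absolute constant
$C_1$ such that $-C\le\re M(\eta/\ell)\le-m_0$ when $\e(t')\ge C_1D$. If there are
such times, their contribution to $-\re\mathcal I$ is comparable to
\[
a\int_{C_1D}^{\e_0}\Bigl(\frac{\e_0}e\Bigr)^a\frac{de}e
=\Bigl(\frac{\e_0}{C_1D}\Bigr)^a-1.
\]
At the other times $|M(\eta/\ell)|\le C(\e(t')/D)^{1/2}$, so they contribute at most
$Ca(\e_0/D)^a$ in absolute value. All these constants are absolute. For $a_0$
small, it follows that
\begin{equation}\label{Ibound}
c\,(\e_0/D)^a-C\le-\re\mathcal I(\eta)\le C(\e_0/D)^a,
\end{equation}
with absolute constants $c,C>0$.

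\emph{The width of the cusp.} We have
$f_*=-\frac12\eta^2+\frac12\eta^3+O(\eta^4)$. So there is an absolute $y_0>0$ such
that $2\le\re\partial_\eta^3f_1\le4$ for $|\eta|\le y_0$. In \eqref{third}, the term
$-C$ of \eqref{Ibound} is divided by $\lambda+1\ge1/a_0$, and is therefore absorbed
by $f_1$. Also $rD\lesssim|\eta_r|+\e\lesssim D$. Thus
\[
\re\partial_\eta^3(f_1+f_2)\simeq1+(\e_0/D)^a\qquad\text{for }|\eta|\le y_0.
\]
On $\T$ write $\eta=-iy$, with $y=2\tan(\xi/2)$. Each $\im f_j$ is odd in $y$, and
$\partial_y^3\im f_j=\re\partial_\eta^3f_j$. Moreover, $\partial_y\im f=\e$ at $y=0$.
Taylor's formula and the embedding $H^{7/2}(\T)\subset C^{3-a/2}$ give, for
$0<y\le y_0$,
\[
\im f=\e y+B(y)+O(\e_0^{1/8}y^{3-a/2}),\qquad
B(y)\simeq y^3\Bigl[1+\Bigl(\frac{\e_0}{y+\e}\Bigr)^a\Bigr].
\]
For $y\le\e$ the error is much smaller than $\e y$. For $y\ge\e$ it is much smaller
than $B(y)$, because $\e_0^{1/8}y^{-a/2}=\e_0^{1/8-a/2}(\e_0/y)^{a/2}$. We conclude
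that
\begin{equation}\label{gap}
\im f\simeq\e y+y^3\Bigl[1+\Bigl(\frac{\e_0}{y+\e}\Bigr)^a\Bigr],\qquad0<y\le y_0.
\end{equation}
Passing to the limit, this also holds at $t=T$.

\emph{No self-contact.} For $|y|\le y_0$ the function $\re f$ is even, and
$\partial_y^2\re f\simeq1$ if $y_0$ is small. With \eqref{gap}, this shows that
$f(\cdot,T)$ is injective on that arc. If $\zeta_1\ne\zeta_2$ in $\T$ are not both inthe arc, then
\[
\re\frac{f_*(\zeta_1)-f_*(\zeta_2)}{\zeta_1-\zeta_2}=\re\frac{w_1+w_2}2\ge cy_0^2,
\]
while $\|f'-f_*'\|_\infty\lesssim\e_0^{1/8}$. Hence $f(\T,T)$ is a Jordan curve.

\emph{Conclusion.} Suppose that $\e(T)>0$. Then the limit curve is regular, and the
arc-chord constants are bounded. Lemmas~\ref{lem:acc}, \ref{lem:R}
and~\ref{lem:dec} bound $u_1$ in $H^2$, $\rho^{\pm1}$ in $H^4$, and the boundary in
$C^{2,1/2}$. Schauder estimates for \eqref{static} then bound $u$ in $C^{2,1/2}$.
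This contradicts Proposition~\ref{prop:local}. Therefore $\e(T)=0$, and
$\e\simeq T-t$.

By \eqref{rho} and Lemma~\ref{lem:Phi}, $\rho\simeq(\e_0/d)^{2/\nu}$. In view of
\eqref{dist}, this is (1), with $z_0=f(1,t)$. The velocity is bounded because
$\|u_1\|_\infty\la\e^{-1/2}$ is integrable in time. The curvature at $z_0$ is
$(1-c_f/\e)/\e$, which gives (2). At time $T$, the derivative $f'$ vanishes only at
$\zeta=1$. Near that point $\re(f-z_0)\simeq y^2$, and $|\im f|\simeq|y|^{3-a}$ by
\eqref{gap}. This is (3).
\end{proof}

\end{document}
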